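\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\one}{\mathbf{1}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\runs}{\operatorname{int}}
\newcommand{\dam}{\operatorname{dam}}
\newcommand{\mn}{\medskip\noindent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}

\begin{document}

\title{Palette sparsification under color degree constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose each vertex $v$ of an $n$-vertex graph has a list $S_v$ of colors, and no color of $S_v$ is on the lists of more than $D$ neighbors of $v$. We prove that for each $\delta>0$ there is a constant $K$ such that, if all lists have size at least $D+K$ and each vertex keeps only
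\[
\ln D+\delta\ln n
\]
random colors from its list, then with probability tending to 1 the graph has a proper coloring from the colors kept.

The coefficient of $\ln D$ is best possible, and for no fixed $K$ can the second term be dropped. The theorem also holds for correspondence coloring.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $G$ be a graph on a set $V$ of $n$ vertices, each with a list $S_v$ of colors. The \emph{color degree} of $v$ in a color of $S_v$ is the number of neighbors of $v$ whose lists contain that color. Let the $L_v$'s be independent uniform $\ell$-subsets of the $S_v$'s (with $L_v=S_v$ if $\ell\ge |S_v|$). Palette sparsification asks how small $\ell$ can be if $G$ is to remain \emph{$L$-colorable}, that is, properly colorable with each $v$ taking a color from $L_v$. Our main result is the following. (We write $\log$ for $\ln$, and \emph{w.h.p.}\ for ``with probability tending to 1 as $n\to\infty$, uniformly in $D\geq 1$, the graph and the lists.'')

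\begin{thm}\label{Tmain}
For each $\delta>0$ there is a $K$ such that, if all color degrees are at most $D$, $|S_v|\ge D+K$ for all $v$, and
\[
\ell\ge \log D+\delta\log n,
\]
then $G$ is $L$-colorable w.h.p.
\end{thm}

Since we may take $D<n$, samples of size $(1+\delta)\log n$ always suffice. When $D=n^{o(1)}$ and the excess of the list sizes over $D$ tends to infinity, however slowly, samples of size $o(\log n)$ suffice.

Both terms are needed. Let $G$ consist of disjoint copies of $K_{D+1}$ and let $S_v=[D+K]$, with $K$ fixed and $D/\log n\to\infty$. For $\ell=O(\log n)$, a given set of $K$ colors is missing from the samples of a given copy with probability $e^{-(1+o(1))K\ell}$. A routine second moment calculation then shows that $L$-colorability requires
\[
\ell\ge(1-o(1))\bigl(\log D+K^{-1}\log(n/D)\bigr).
\]

The subject began with Assadi, Chen and Khanna \cite{ACK}, who showed that $\ell=O(\log n)$ is enough when $G$ has maximum degree $D$ and $S_v=[D+1]$. The closest predecessor of Theorem~\ref{Tmain} is the sharp form of this due to Kahn and Kenney \cite{KK1,KK2}.

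\begin{thm}\label{TKK}
Let $\delta>0$ be fixed. A graph of maximum degree at most $D$, with arbitrary lists of size $D+1$, is w.h.p.\ $L$-colorable when $\ell=(1+\delta)\log n$.
\end{thm}

For $(1+\eps)D$ colors, Alon and Assadi \cite{AA} showed that $\ell=O_\eps(\sqrt{\log n})$ suffices. Theorem~\ref{Tmain} says that a bounded number of extra colors already removes nearly all of the dependence on $n$. As far as we know this is new even for ordinary coloring under a maximum degree bound.

Under a maximum degree bound the full lists give a coloring greedily. With only color degrees bounded, colorability from the full lists is itself a well-known problem. Reed \cite{Reed} conjectured that lists of size $D+1$ suffice, Bohman and Holzman \cite{BH} disproved this, and Haxell \cite{Haxell} showed that $2D$ is enough. The best published bound that we know is that of Reed and Sudakov \cite{RS}, which is also the engine of the ``sparse phase'' of \cite{KK1,KK2}:

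\begin{thm}\label{TRS}
If all color degrees are at most $D$, then lists of size $D+o(D)$ admit a proper coloring.
\end{thm}

Whether $o(D)$ can be replaced by $O(1)$ is asked in \cite{BH,RS} and again in \cite{KK1}. Theorem~\ref{Tmain}, applied to many disjoint copies of a graph, implies that it can, so Theorem~\ref{TRS} is of no use to us as a starting point. Some excess over $D+1$ is needed for sparsification even when the full lists do admit a coloring. Indeed, finding a perfect matching in a $(D+1)$-regular bipartite graph is such a coloring problem, and there are examples in which a random $o(1)$ fraction of the edges contains no perfect matching \cite{GKK}.

We work in the setting of Loh and Sudakov \cite{LS}. Let $H$ be a graph whose vertex set is partitioned into independent \emph{blocks} $S_v$ ($v\in V$, $|V|=n$). It has \emph{local degree one} if no vertex has two neighbors in one block. An \emph{independent transversal} is an independent set with one vertex in each block.

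\begin{thm}\label{TIT}
For each $\delta>0$ there is a $K$ such that the following holds. If $H$ has maximum degree at most $D$, local degree one and blocks of size at least $D+K$, and $\ell\ge\log D+\delta\log n$, then w.h.p.\ $\bigcup L_v$ contains an independent transversal.
\end{thm}

Theorem~\ref{Tmain} is the case in which the vertices of $H$ are vertex--color pairs, two being adjacent when they give the same color to adjacent vertices. Theorem~\ref{TIT} also covers correspondence coloring.

Our $K$ is very large, and we do not recover the list size $D+1$ of Theorem~\ref{TKK}. Perhaps the following is true; we cannot prove it even for $L_v=S_v$.

\begin{conj}
For fixed $\delta>0$, if color degrees are at most $D$, $|S_v|=D+2$ for all $v$, and $\ell=(1+\delta)\log n$, then $G$ is $L$-colorable w.h.p.
\end{conj}

The next section outlines the proof and the rest of the paper.

\section{Sketch}\label{Sketch}

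Fix a small $\delta$ and put $r=\delta\log n$. We may assume that
\begin{equation}\label{setup}
H\text{ is $D$-regular},\qquad |S_v|=D':=D+K,\qquad K^2\le D\le n,
\end{equation}
and that $L_v$ consists of the contents of $\log D+9r$ \emph{slots}, each holding an independent uniform element of $S_v$.
[Degrees are less than $n$, so we may take $D\le n$. Using $K^2+K$ as the constant of the theorem lets us take $D\ge K^2$. Blocks may be cut down to random subsets of the right size. To make $H$ regular, take $2D$ copies and put a $(D-d(x))$-regular graph on the copies of each $x$. This at most triples $\log n$, which is paid for by decreasing $\delta$.]
The slots of each block form five \emph{batches}, the first four of size $r$.

As in \cite{KK1,KK2}, we use the decomposition of \cite[Lemma 2.3]{ACK}, but we apply it to $H$ rather than $G$.

\begin{lemma}\label{Ldec}
For $\eps_1>0$, the vertices of a $D$-regular graph can be partitioned into sets $C_0,C_1,C_2,\ldots$ so that:

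\noindent{\rm(a)} each $x\in C_0$ has more than $\eps_1D$ neighbors with which it has fewer than $(1-\eps_1)D$ common neighbors;

\noindent{\rm(b)} for $i\ge1$ we have $(1-\eps_1)D\le|C_i|\le(1+6\eps_1)D$, and each $x\in C_i$ satisfies $|N(x)\sm C_i|<7\eps_1D$ and $|C_i\sm N(x)|<6\eps_1D$.
\end{lemma}

Take $\eps_1=\eps^{10}$. Add to each $C_i$ ($i\ge1$) those vertices of $C_0$ with at most $\eps D$ nonneighbors in $C_i$; there are at most $8\eps_1D$ of them. The enlarged sets are disjoint, and we call them \emph{clusters}. Their vertices are \emph{dense} and all others are \emph{sparse}. For a dense $x$, with block $v(x)$ and cluster $Q=Q(x)$, let $N'(x)$ be the set of its dense neighbors outside $Q$, and put
\[
e_x=|N(x)\sm Q|/D,\qquad a_x=|Q\sm(N(x)\cup\{x\})|/D .
\]
With bars denoting averages over $Q$,
\begin{equation}\label{cluster}
e_x,a_x\le2\eps,\qquad \bar e,\bar a=O(\eps^{10}),\qquad |Q|/D=1+1/D-\bar e+\bar a .
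\end{equation}
A sparse vertex has at least $\eps D$ nonneighbors in each cluster, and at least $\eps^{20}D^2/3$ nonedges in its neighborhood.

Two vertices of a cluster have a common neighbor, so they lie in different blocks. We may therefore regard dense vertices as the \emph{edges} of a simple bipartite graph whose \emph{nodes} are the blocks and the clusters. For a set $W$ of nodes, let
\[
\out W=\{x:v(x)\in W,\ Q(x)\notin W\},\qquad \inn W=\{x:v(x)\notin W,\ Q(x)\in W\}.
\]

\mn
\textbf{Sparse phase.}
A random greedy process covers some blocks by sparse vertices, and some by nonadjacent pairs from a cluster. It gains a little because nonadjacent neighbors of a sparse vertex can both be chosen. (These two sources of gain are those of \cite{MR,ACK,KK1,KK2}.) Each unused cluster then spreads one unit of weight over its surviving vertices, in such a way that an uncovered block \emph{expects} slightly more than one unit.

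The surplus may be as small as $K/D$, and we cannot secure it block by block. So we order the blocks in such a way that a set with small boundary is a union of few intervals, and secure the surplus on intervals. This gives Hall's condition in a robust form.

\mn
\textbf{Dense phase.}
It remains to match the uncovered blocks to clusters. A block may meet many clusters, so we cannot treat the clusters one at a time. We show that the robust Hall condition survives sampling; this is where $\log D$ enters. We then pass to an independent subset of the sample that still satisfies Hall's condition.

\medskip
Section~\ref{Prelim} collects tools. The sparse phase occupies Sections~\ref{Process}--\ref{Choosing}, with the proof of Lemma~\ref{Llocal} postponed to Section~\ref{Conc}. The dense phase is in Section~\ref{Match}, with the proof of Lemma~\ref{Lconf} postponed to Section~\ref{Conf}.

\mn
\textbf{Usage.}
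The parameters are chosen in the order
\[
\delta\gg\eps\gg\zeta\gg1/m_0\gg1/m\gg1/K,
\]
and then $n$ is large. We set $\gamma=\eps^{21}$ and $\iota=K/D$ (so $\iota\le 1/K$). Constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are absolute. The letter $M$ denotes constants depending only on $\delta$ and $\eps$, and $C$ denotes constants that may depend on all parameters except $K$; both may change from line to line. An $o(1)$ can be made as small as we like, in terms of $\delta,\eps,\zeta,m_0$, by taking $m$ large and then $K$ large. For a function $f$ and a set $X$ we write $f(X)=\sum_{x\in X}f(x)$. We ignore immaterial roundings. Short justifications are sometimes put in square brackets.

\section{Preliminaries}\label{Prelim}

We use the Chernoff bounds in the following form. If $X$ is a sum of independent $[0,1]$-valued variables, then $\pr(X\ge t)\le(e\E X/t)^t$ and $\pr(X\le\E X/2)\le e^{-\E X/8}$. We also use the Azuma--Hoeffding and Efron--Stein inequalities, and the following case of the Local Lemma (see \cite{AS}).

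\begin{lemma}\label{LLL}
Let $G_j$ be finitely many functions of independent uniform signs. Suppose $G_j$ depends on a set $V_j$ of signs, and $\pr(|G_j|>t)\le2\exp[-t^2/(2b_j^2|V_j|)]$ for all $t$. If $x_j>0$ and $\sum_{j:y\in V_j}x_j\le q\le1/2$ for each sign $y$, then some outcome has
\[
G_j^2\le2b_j^2|V_j|\bigl(\log(2/x_j)+2q|V_j|\bigr)\quad\text{for all }j.
\]
\end{lemma}

\noindent[The $j$th inequality fails with probability at most $x_je^{-2q|V_j|}\le x_j\prod(1-x_i)$, the product being over those $i$ with $V_i\cap V_j\ne\emptyset$.]

\medskip
The next theorem is the form given by Kyng, Luh and Song \cite{KLS} to the theorem of Marcus, Spielman and Srivastava \cite{MSS}.

\begin{thm}\label{TKLS}
For independent, finitely supported real variables $\xi_i$ and vectors $u_i$, some outcome satisfies
\[
\Bigl\|\sum(\xi_i-\E\xi_i)u_iu_i^T\Bigr\|\le4\Bigl\|\sum\operatorname{Var}(\xi_i)|u_i|^2u_iu_i^T\Bigr\|^{1/2}.
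\]
\end{thm}

An \emph{energy} on a finite set is a form $\cE(f)=\sum c_{uv}(f(u)-f(v))^2+\sum\kappa_uf(u)^2$ with nonnegative coefficients. We write $\cE(W)$ for $\cE(\one_W)$.

\begin{cor}\label{Cround}
If $(f(u)-f(v))^2\le R\,\cE(f)$ for all $u,v,f$, and $\tau>0$, then the $c_{uv}$'s can be replaced by nonnegative multiples of $\tau$ so that each $\cE(f)$ changes by at most $4\sqrt{\tau R}\,\cE(f)$.
\end{cor}

\noindent[Round $c_{uv}$ at random, without bias, to an adjacent multiple of $\tau$. The variance is at most $\tau c_{uv}$. Apply Theorem~\ref{TKLS} in the inner product $\cE$, modulo its kernel.]

\medskip
We need two consequences. The first is a version of the thin trees of Harvey and Olver \cite{HO}, and the second is an additive sparsifier as in \cite{BST}. For a subset $W$ of an ordered set, $\runs(W)$ is the least number of intervals with union $W$.

\begin{lemma}\label{Lthin}
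If $f(u)^2\le R\,\cE(f)$ for all $u$ and $f$, then there is an ordering in which $\runs(W)=O(R\,\cE(W))$ for every $W$.
\end{lemma}

\begin{proof}
The form $\cE'(f)=\min_c\cE(f-c)$ is the energy with coefficients $c_{uv}+\kappa_u\kappa_v/\sum\kappa$ and no second sum. It satisfies $\cE'\le\cE$ and $(f(u)-f(v))^2\le4R\,\cE'(f)$. Round it with $\tau=1/(256R)$. The pairs with nonzero coefficients then form a connected graph with $O(R\,\cE(W))$ edges leaving each $W$. List the points in depth-first order along a spanning tree of this graph. At most twice that many consecutive pairs are separated by $W$, and $R\,\cE(W)\ge1$ for $W\neq\emptyset$.
\end{proof}

\begin{lemma}\label{Lsparsify}
Let $h$ be a nonnegative matrix with row and column sums at most $\Delta$, and let $0<\beta\le\Delta$. There is a nonnegative $h'$, with $O(\Delta^2/\beta^2)$ nonzero entries in each row and column, such that $|h(T\times U)-h'(T\times U)|\le\beta(|T|+|U|)$ for all sets $T$ of rows and $U$ of columns.
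\end{lemma}

\begin{proof}
Let $\cE(f)=\sum h(y,a)(f(y)-f(a))^2+\Delta|f|^2\le3\Delta|f|^2$. Corollary~\ref{Cround}, with $R=2/\Delta$ and $\tau=\beta^2/(288\Delta)$, changes $\cE(f)$ by at most $\beta|f|^2$. Taking $f=\one_T\pm\one_U$ gives the estimate, and taking $f$ to be the indicator of a point shows that the new row and column sums are at most $2\Delta$.
\end{proof}

\mn
\emph{Tests.}
A \emph{test} of a vertex $x$ is a coin toss that succeeds with probability $1/D'$, independently of the past. An event of any prescribed probability at most $M/D$ can be realized, using $3M$ tests of $x$ and a further coin, in such a way that it implies a successful test.

\begin{lemma}\label{Ltest}
An adaptive sequence of tests can be coupled with a batch of $b$ slots per block so that the following holds. If, for each $x$, the number of tests of $x$ plus the number of successes in its block is at most $b$, then every successfully tested vertex lies in a slot.
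\end{lemma}

\begin{proof}
To test $x$, take a slot of its block that has produced no success and has not been used for $x$. Given the past, it holds $x$ with probability at least $1/D'$. Declare success if it does and an independent coin, biased to make the probability exactly $1/D'$, agrees. Reveal only the result of the test.
\end{proof}

\mn
\emph{Local sets.}
Consider finitely many independent variables, each of which is either null or takes one of finitely many \emph{values}, different variables having different values. A value $\alpha$ has probability $p(\alpha)$ and carries at most $C$ vertices of $H$. Let $J$ be a graph on the values with $p(N_J(\alpha))\le C$ for all $\alpha$. In any outcome, each value that occurs outputs some of its vertices, by a rule that looks only at its ball of radius $C$ in the subgraph of $J$ induced by the values that occur. We call the union $I$ of the outputs a \emph{$C$-local set}.

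A function $F$ on sets of vertices has \emph{coefficients} $c(y)\geq 0$ if $|F(X)-F(X')|\le c(X\triangle X')$ for all $X,X'$. We write $c(\alpha)$ for the sum of $c$ over the vertices of $\alpha$, and call $F$ a \emph{$\theta$-statistic} if
\[
c(y)\le\theta\le1\ \text{ for all }y\qquad\text{and}\qquad\sum_\alpha p(\alpha)c(\alpha)\le C.
\]

\begin{lemma}\label{Llocal}
Let $I$ be $C$-local, and let $F,F_1,F_2,\ldots$ be $\theta$-statistics, evaluated at $I$.

\noindent{\rm(a)} If the event $\cC$ fixes at most $C$ of the variables, then $\E[(F-\E F)^2\mid\cC]\le C'\theta$, where $C'$ depends only on $C$.

\noindent{\rm(b)} Suppose the coefficients $c_i$ of the $F_i$'s satisfy $\sum_ic_i(y)\le C$ for all $y$, and $\theta$ is small enough in terms of $C$ and $\beta\in(0,1)$. Then some outcome of positive probability has $|F_i-\E F_i|\le\beta$ for all $i$.

\noindent{\rm(c)} Suppose in addition that there are at most $n^C$ variables and statistics, and that each variable is sampled $N\ge(\log n)/C$ times, independently. Then w.h.p.\ the outcome in {\rm(b)} can be formed by choosing one of the samples of each variable.
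\end{lemma}

Part (c) plays the role of the two-step procedure in \cite{KK1,KK2}: the samples must behave with high probability, but the choice among them need only exist.

\section{A random partial transversal}\label{Process}

Let $j_v$ and $n_v$ be the numbers of sparse and dense vertices in $S_v$. Call $v$ \emph{heavy} if $j_v\ge(1-\gamma)D$ and \emph{light} otherwise. With $\beta_v=\gamma j_v/D'$, put
\[
\pi_v=\begin{cases}1-(1-\beta_v)^m&\text{if $v$ is heavy,}\\ 0&\text{if }j_v<K/2,\\(1+\gamma/2)j_v/D&\text{otherwise,}\end{cases}
\qquad\quad\pi'_v=\frac{\pi_v}{1-(1-\beta_v)^m}
\]
(with $\pi'_v=0$ if $\pi_v=0$). Then $\pi'_v\le\pi_v(1+1/(m\beta_v))=\pi_v+o(1)$. For light $v$,
\begin{equation}\label{light}
1-\pi_v\ge\gamma/2,\qquad 1-\pi_v+\iota/2+\gamma\pi_v/3\le n_v/D\le4(1-\pi_v).
\end{equation}
Put $q_y=\pi_v/j_v$ for sparse $y\in S_v$. This is either 0 or between $1/(2D)$ and $(1+2\gamma)/D$. Put $q_x=a_x/D$ for dense $x$, and $q_v=q(S_v)$.

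\mn
\textbf{Picks.}
Each block $v$ is independently \emph{active} with probability $\pi'_v$, and \emph{idle} otherwise. An active block receives a uniform time $t\in[m]$ and draws $m$ independent uniform vertices from $S_v$. Each sparse $y$ that is drawn becomes a \emph{candidate} with probability $\gamma/s_t(y)$. At time $t$ the block \emph{picks} its first live candidate, if there is one. Here a vertex is \emph{live} at time $t$ if none of its neighbors was picked earlier, and $s_t(y)$ is the probability that $y$ is live at time $t$. (Thus the $s_t$'s are defined recursively.) A pick is \emph{retained} if no neighbor is picked at the same time.

\mn
\textbf{Offers.}
An \emph{offer} is an ordered pair $(x,x')$ of distinct nonadjacent vertices of one cluster, lying in light blocks $v,v'$. Independently, each $x$ makes at most one offer $(x,x')$, each with probability
\[
\frac{5}{D^2(1-\pi'_v)(1-\pi'_{v'})}.
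\]
An offer is \emph{valid} if it is made and $v,v'$ are idle; this has probability $5/D^2$. A valid offer is \emph{accepted} unless one of its vertices has a picked neighbor, or another valid offer has the same cluster, shares a block with it, or contains a neighbor of one of its vertices.

\medskip
Let $I$ consist of the retained picks and the vertices of the accepted offers. It is independent and meets each block at most once.

It is also $C$-local. The value of an active block is its time and its sequence of candidates, and the value of a dense vertex is its offer. Join two values in $J$ if they carry adjacent vertices, involve a common block, or are offers in one cluster. The values carrying $y$ have total probability at most $Cq_y$. So a function whose coefficients satisfy $c\le\theta$ and $\sum q_yc(y)\le M$ is a $\theta$-statistic. The same remarks apply to the set of vertices picked before a given time.

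Call an event \emph{admissible} if it says that certain light blocks are idle and certain offers are made, $O(1)$ of each.

\begin{lemma}\label{Lproc}
The process is well defined, and with $\Lambda=O(\log(1/\eps))$ the following hold for distinct sparse $y,y'$.

\noindent{\rm(a)} $\pr(y\in I)=(1+o(1))q_y$ and $\pr(N(y)\cap I=\emptyset)\ge\gamma$.

\noindent{\rm(b)} Given an admissible event, $y$ is picked with probability at most $\Lambda/D$, and $y,y'$ are both picked with probability at most $\Lambda^2/D^2$.

\noindent{\rm(c)} Given that it is valid, an offer is accepted with probability at least $1/2$.
\end{lemma}

\begin{proof}
We show by induction on $t$ that, for sparse $y$,
\begin{equation}\label{ind}
s_t(y)\ge s_t:=\max\{\gamma,\,1-(1+3\gamma)t/m\},\qquad \pr(y\text{ is picked at }t)=(1+o(1))q_y/m.
\end{equation}

Suppose the first assertion holds at time $t$, and let $y\in S_v$ with $\pi_v>0$. Let $R$ be the average of $\one[z\text{ is live at }t]/s_t(z)$ over sparse $z\in S_v$. Then $\E R=1$. Since the local degree is one and $j_v\geq K/2$, $R$ is an $(M/K)$-statistic of the earlier picks. So $R=1+o(1)$ with probability $1-C/\sqrt K$, even after fixing $O(1)$ variables. Given the earlier picks and that $v$ has time $t$, a live $y$ is picked with probability
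\begin{equation}\label{pick}
\frac{q_y}{\pi'_vs_t(y)}\cdot\frac{1-(1-\beta_vR)^m}{R\,(1-(1-\beta_v)^m)}.
\end{equation}
The second factor is at most $m$ and, by concavity, lies between $1$ and $1/R$.

Moreover $\pr(y\text{ is live at }t\mid v\text{ has time }t)=s_t(y)+o(1)$.
[Before time $t$, the conditioning has the effect of making $v$ idle. With $v$ idle, whether $y$ is live is determined by the values that can be reached from $y$ in $m$ steps, and these carry at most $C$ vertices in expectation. Each of these vertices, like $y$, has at most one neighbor in $S_v$. So the draws of $v$ are relevant with probability at most $C/D$.]
This gives the second assertion of \eqref{ind}.

For the first assertion, fix a sparse $x$. Let $N^+$ be the set of its sparse neighbors $y$ with $q_y>0$, and let $X$ be the number of these picked before $t$. Then $\E X\le(1+3\gamma)(t/m)|N^+|/D$, which gives the second bound in the definition of $s_t$. Call times up to $m/100$ \emph{early}. We claim that, once these have passed,
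\begin{equation}\label{gain}
(1-|N^+|/D)/2+\pr(X\ge2)=\Omega(\eps^{20}).
\end{equation}

We may assume that $|N^+|\ge(1-\eps^{20}/6)D$, so that $N^+$ spans at least $\eps^{20}D^2/6$ nonedges. Take one, $yy'$, and let $u\neq u'$ be the blocks of its ends. With probability at least $1/2$, neither $u$ nor $u'$ has an early time and no vertex of $N(x)\cup N(y)\cup N(y')$ is picked early. In such an outcome, change the values of $u$ and $u'$ so that they have early times and have $y$ and $y'$ as first candidates. By induction on time, the early picks are then the old ones together with $y$ and $y'$. Each of $u,u'$ has such a value with probability $\Omega(1/D)$. [Compute as in \eqref{pick} with all vertices treated as live, using $s_t\ge0.98$.] So with probability $\Omega(D^{-2})$ the early picks in $N(x)$ are exactly $y$ and $y'$. These events are disjoint for different pairs, and \eqref{gain} follows.

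Since $\pr(X\ge1)\le\E X-\pr(X\ge2)$ and $\gamma\ll\eps^{20}$, this completes the induction. A dense vertex lies in a valid offer with probability at most $20\eps/D$. So we expect at most $(1-|N^+|/D)/2$ dense neighbors of $x$ in $I$, and \eqref{gain} also gives the second part of (a).

For (b), reveal the times first and then the candidates in order of time. When $R\ge1/2$, \eqref{pick} is at most $2q_y/(\pi'_vs_t)$. Given any values of the blocks of $y$ and $y'$, one of the relevant $R$'s is below $1/2$ with probability at most $C/K$. Hence, given an admissible event, $y$ is picked at $t$ with probability at most $3/(ms_tD)$, and $y,y'$ are picked at $t,t'$ with probability at most $9/(m^2s_ts_{t'}D^2)$. Summing over times gives (b). Taking $t=t'$ and summing over $y'\in N(y)$ shows that $y$ is picked but not retained with probability $o(q_y)$, which completes (a).

For (c), condition on validity. By (b), there is a picked neighbor with probability at most $4\eps\Lambda$. There are $O(\eps D^2)$ competing offers that share no block with ours, each valid with probability at most $5/D^2$. There are $O(\eps Dn_v)$ that share only the block $v$, each valid with probability at most $5/(D^2(1-\pi'_v))$. There are $O(D)$ that share both blocks, each valid with probability at most $M/D^2$. By \eqref{light} the total is $O(\eps)$.
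\end{proof}

Let $\chi_v$ indicate that $I$ misses $S_v$, and let $\rho_v=\E\chi_v$. For dense $x$ let $z_x=\pr(x\in I)\le10q_x$, and let $z_v$ be the sum of these over $S_v$. Call a cluster \emph{sold} if it meets $I$; this has probability $z_Q=\frac12\sum_{x\in Q}z_x$. Heavy blocks have $\rho_v=o(1)$. For light $v$,
\begin{equation}\label{rho}
\rho_v=1-(1+o(1))\pi_v-z_v=(1+O(\eps))(1-\pi'_v).
\end{equation}
If $Q$ has $hD$ vertices in heavy blocks, then (c) gives
\begin{equation}\label{zQ}
z_Q\ge2.4\,\bar a-10\eps h.
\end{equation}

\section{Clusters}\label{Clusters}

We now define random weights on the dense vertices. The \emph{slack} of a cluster, and of a light block, is
\[
\kappa_Q=\bar e+\bar a+(\iota+\gamma\bar q)/20,\qquad
\kappa_v=\iota+\gamma q_v+\frac1D\sum_{x\in S_v}(e_x+\kappa_{Q(x)}).
\]
Here $\bar q$ is the average of $q_{v(x)}$ over $Q$. From now on, sums over $x\in S_v$ are over dense $x$.

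We first fix targets. For $x$ in a heavy block let $u_0(x)=1/(2D)$. For $x$ in a light block $v$ let
\[
u_0(x)=(1-\iota/8-\gamma q_v/16+\gamma a_x/4)/D-z_x .
\]
For light $v$, \eqref{light} and \eqref{rho} give $n_v/D-z_v\ge\rho_v+\iota/2+\gamma\pi_v/4$, so $u_0(S_v)\ge\rho_v+\iota/4+\gamma q_v/8$. By \eqref{cluster} and \eqref{zQ},
\[
u_0(Q)\le\frac{|Q|}D\Bigl(1-\frac\iota8-\frac{\gamma\bar q}{16}+\frac{\gamma\bar a}4\Bigr)-2z_Q-\frac h3\le1-z_Q-\kappa_Q .
\]
Hence $u(x):=u_0(x)(1+(e_x+\kappa_{Q(x)})/4)$ lies in $[1/(2D),1.1/D]$ and satisfies
\begin{equation}\label{target}
u(S_v)\ge\rho_v+\kappa_v/8\ \text{ for light }v,\qquad u(Q)\le1-z_Q-\kappa_Q/3 .
\end{equation}

For $x\in S_v$ let $\xi_x=\chi_v/\rho_v$ if $v$ is light, and $\xi_x=1$ if $v$ is heavy. (The weights of vertices in heavy blocks will eventually be discarded.) Call $x$ \emph{free} if it has no sparse neighbor in $I$. Let $\lambda$ be a probability vector on $Q$ with
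\begin{equation}\label{box}
\tfrac12u(x)/u(Q)\le\lambda_x\le2u(x)/u(Q),
\end{equation}
so that $1/(4D)\le\lambda_x\le5/D$. For $x\in Q$ define
\[
Z_Q=\sum_{x'\in Q\text{ free}}\lambda_{x'}\xi_{x'},\qquad
g(x)=\frac{\lambda_x\one[x\text{ free, }Q\text{ not sold}]}{\max\{Z_Q,\eps^2\}},\qquad w(x)=g(x)\xi_x .
\]
Always $w(Q)\le1$, $g(x)\le5\eps^{-2}/D$ and $w(x)\le\eps^{-24}/D$.

\begin{lemma}\label{Llambda}
For each $\lambda$ as in \eqref{box} and each admissible $\cC$,
\begin{equation}\label{Zconc}
\pr(|Z_Q-1|>\eps\mid\cC)\le\eps^8 .
\end{equation}
Moreover $\lambda$ can be chosen so that $\E w(x)\ge u(x)$ for all $x\in Q$.
\end{lemma}

\begin{proof}
The factors $\xi_x$ can be large, and we handle them by conditioning. Call a light $v$ \emph{mixed} if $\pi_v>\eps$. For $x\in S_v$, let $\xi'_x=\one[v\text{ idle}]/(1-\pi'_v)$ if $v$ is mixed and $\xi'_x=1$ otherwise, and let $\xi''_x=\xi_x\one[v\text{ mixed and active}]$. By \eqref{rho} and Lemma~\ref{Lproc}(a),
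\begin{equation}\label{tilt}
\xi_x-\xi''_x\le(1+O(\eps))\xi'_x,\qquad\E\xi''_x=o(\pi_v).
\end{equation}
Multiplying by the $\xi'_x$'s of distinct blocks amounts to conditioning on an admissible event. The second estimate persists under admissible conditioning, since it does not involve offers and light blocks are idle with probability at least $\gamma/3$.

For any set $X$ of $O(D)$ dense vertices, $\sum_{x\in X}\lambda_x\xi_x$ has mean $\lambda(X)$. It is an $(M/D)$-statistic if $X$ meets each block at most once. In particular $Z^0:=\sum_{x\in Q}\lambda_x\xi_x$ has $\E[(Z^0-1)^2\mid\cC]\le C/D$. By \eqref{tilt} and Lemma~\ref{Lproc}(b), $\E[Z^0-Z_Q\mid\cC]=O(\Lambda\bar e)+o(1)$. [The $O(1)$ vertices in blocks named by $\cC$ contribute at most $M/D$.] This gives \eqref{Zconc}.

Next we show that
\begin{equation}\label{destroy}
\pr(Z_Q<\eps^2)\le\kappa_Q/3 .
\end{equation}
We exclude three events. First, $Z^0<1-\eps^2$, which has probability at most $C/D$. Second, $\sum_{x\in Q}\lambda_x\xi''_x>\eps^2$, which has probability $o(\bar q)$. Third, that some sparse $y\in I$ has $\sum_{x\in N(y)\cap Q}\lambda_x\xi_x>1-\eps/8$. Such a $y$ has at least $D/M$ neighbors in $Q$. So there are at most $MD$ possibilities for $y$, and the values carrying them have total probability at most $C$. As $y$ has $\eps D$ nonneighbors in $Q$, the sum has mean at most $1-\eps/4$. Applying Lemma~\ref{Llocal}(a) conditionally on each such value, we see that the third event also has probability at most $C/D$.

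Put $k_y=\sum_{x\in N(y)\cap Q}\lambda_x(\xi_x-\xi''_x)$, and let $y,y'$ run over the sparse vertices of $I$. Outside the three events, $Z_Q<\eps^2$ implies $\sum k_y\ge1-3\eps^2$, and therefore $\sum_{y\ne y'}k_yk_{y'}\ge\eps/10$. By \eqref{tilt} and Lemma~\ref{Lproc}(b), the last sum has mean at most $O(\Lambda^2\bar e^2)+M/D$. Since $\bar e=O(\eps^{10})$ and $C/D=o(\iota)$, we have \eqref{destroy}.

Finally,
\begin{equation}\label{crude}
0.9\lambda_x\le\E w(x)\le1.1\lambda_x .
\end{equation}
The upper bound follows from \eqref{tilt} and \eqref{Zconc}. For the lower bound we use $\E\xi_x=1$ and the fact that, after weighting by $\xi'_x$, the probability that $Q$ is sold, $x$ is not free or $Z_Q>1+\eps$ is $O(\Lambda\eps)$.

By \eqref{crude}, the continuous map sending $\lambda$ to the probability vector proportional to $u(x)\lambda_x/\E w(x)$ preserves \eqref{box}. By Brouwer's theorem it has a fixed point, at which $\E w(x)=u(x)\E w(Q)/u(Q)$. Now $w(Q)=1$ unless $Q$ is sold or $Z_Q<\eps^2$, so \eqref{destroy} and \eqref{target} give $\E w(Q)\ge u(Q)$.
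\end{proof}

Fix such a $\lambda$ on every cluster. We must still suppress vertices whose neighbors in other clusters are used or carry too much weight. Let $\psi$ be 1 on $[0,\sqrt\eps/2]$, 0 on $[\sqrt\eps,\infty)$ and linear in between. Define $\varphi$ in the same way, with breakpoints $1/10$ and $1/8$. For $x$ in a light block $v$ put
\[
\psi_x=\psi\bigl(w(N'(x))+|I\cap N'(x)|\bigr),
\]
and let
\[
\sigma_v=\frac1{\rho_v}\sum_{x\in S_v}g(x)\psi_x,\qquad\varphi_v=\frac1D\sum_{x\in S_v}\varphi(Dg(x)\psi_x).
\]
Thus $\sigma_v$ is the weight that $v$ receives if it is uncovered.

Before estimating these, we record their coefficients as functions of an arbitrary vertex set $I$. Let $T_x=Q(x)\cup N(x)$, and
\begin{align*}
h(x,y)&=\one[y\in T_x]+D^{-1}|\{x'\in Q(x):y\in T_{x'}\cup S_{v(x')}\}|,\\
h'(x,y)&=\one[y=x]+D^{-1}\bigl(h(x,y)+\one[y\in S_{v(x)}]\bigr).
\end{align*}
Adding or removing $y$ changes $g(x)$ by at most $Mh(x,y)/D$, and changes $w(x)+\one[x\in I]$ by at most $Mh'(x,y)$. So $\sigma_v$ and $\varphi_v$ have coefficients
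\[
c_v(y)=\frac MD\sum_{x\in S_v}\Bigl(h(x,y)+\sum_{z\in N'(x)}h'(z,y)\Bigr).
\]
From the definitions, $\sum_xh(x,y)=O(D)$ and $\sum_zh'(z,y)=O(1)$, while
\[
\sum_yq_yh(x,y)\le M(e_x+\kappa_{Q(x)}),\qquad\sum_yq_yh'(z,y)\le M/D.
\]
The vertices of a block have distinct clusters and disjoint neighborhoods, so $\sum_{x\in S_v}h(x,y)=O(1)$. Altogether,
\begin{equation}\label{tame}
c_v(y)\le M/D\le M\kappa_v/K,\qquad\sum_vc_v(y)\le M,\qquad\sum_yq_yc_v(y)\le M\kappa_v .
\end{equation}

\begin{lemma}\label{Lsupply}
For light $v$, $\ 1+\kappa_v/12\le\E\sigma_v=O(1)\,$ and $\,\E\varphi_v=O(\Lambda\eps n_v/D)$.
\end{lemma}

\begin{proof}
Let $x\in S_v$, and let $\cC$ be either trivial or the event that $v$ is idle. If $\psi_x<1$, then one of the following occurs.

(i) Some vertex of $N'(x)$ lies in a valid offer. The conditional probabilities that these offers are valid sum to $O(\eps e_x)$. Given that one of them is valid, $g(x)$ has mean $O(1/D)$, by \eqref{Zconc}.

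(ii) $\sum_{z\in N'(x)}\lambda_z\xi_z>\sqrt\eps/8$. The sum has mean $O(\eps)$, so this has conditional probability at most $C/D$.

(iii) $\sum_{z\in N'(x)}w(z)\one[Z_{Q(z)}<1/2]>\sqrt\eps/4$. By \eqref{tilt} and \eqref{Zconc} the sum has conditional mean $O(\eps^6e_x)$, so this has conditional probability $O(\eps^5e_x)$.

In particular $\pr(\psi_x<1)=O(\eps)$. The term of $x$ in $\varphi_v$ vanishes when $x$ is free, its cluster is not sold, $Z_{Q(x)}\le2$ and $\psi_x=1$. This gives the bound on $\E\varphi_v$. Using \eqref{tilt} we also obtain
\[
\E[w(x)(1-\psi_x)]\le\bigl(O(\eps e_x)+C/D+o(\pi_v)\bigr)/D.
\]
So by Lemma~\ref{Llambda} and \eqref{target}, $\E[\chi_v\sigma_v]=\sum_{x\in S_v}\E[w(x)\psi_x]\ge\rho_v+\kappa_v/10$. By \eqref{crude} and \eqref{light}, $\E[\chi_v\sigma_v]=O(\rho_v)$. Finally, summing over the values $\alpha$ that carry a vertex of $S_v$, and using Lemma~\ref{Llocal}(a),
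\[
|\E[\chi_v\sigma_v]-\rho_v\E\sigma_v|\le\sum_\alpha p(\alpha)\,\E\bigl[|\sigma_v-\E\sigma_v|\bigm|\alpha\bigr]\le Cq_v/\sqrt D=o(\kappa_v).\qedhere
\]
\end{proof}

\section{Choosing the partial transversal}\label{Choosing}

We now bring in the first three batches of slots. Let $k$ be the largest power of two not exceeding $\eps^{30}\log n$. The sparse phase ends with weights $\omega$ on the dense vertices. Call $x\in S_v$ \emph{intact} if $v$ is light and $\omega(x)\ge1/(10\rho_vD)$, and put
\[
\dam(v)=D^{-2}|\{(x,x'):x\in S_v,\ x'\in Q(x),\ x\text{ or }x'\text{ is not intact}\}| .
\]

\begin{prop}\label{Psparse}
W.h.p.\ the first three batches contain an independent partial transversal $I^*$ that covers all heavy blocks, and for which there are weights $\omega$ as follows. They are supported on dense vertices that lie in uncovered blocks and have no neighbor in $I^*$. On the uncovered blocks and the clusters, define
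\[
\cE(f)=\sum_x\omega(x)(f(v(x))-f(Q(x)))^2+\sum_v\kappa_vf(v)^2+\sum_Q(1-\omega(Q))f(Q)^2 .
\]

\noindent{\rm(a)} We have $\omega(x)\le\eps^{-24}/D$ and $\omega(Q)\le1$. For uncovered $v$, $\,1/2\le\omega(S_v)=O(1)$. If $\omega(x)>0$ then $\omega(N'(x))\le\sqrt\eps$.

\noindent{\rm(b)} If $W=A\cup Y$, where $A$ is a set of uncovered blocks and $Y$ is a set of fewer than $|A|$ clusters, then
\[
\omega(\out W)\ge\cE(W)/40\qquad\text{and}\qquad\dam(A)\le M\cE(W).
\]

\noindent{\rm(c)} Each uncovered block has a set $P_v$ of at least $\rho_vD/2$ dense vertices, all but at most $\zeta D$ of them intact, and $k$ slots that, given all information used in the construction, are independent and uniform on $P_v$.
\end{prop}

The proof takes up the rest of this section.

\mn
\emph{Groups.}
Define an energy on the light blocks by
\[
\cE_0(f)=D^{-2}\sum_Q\sum_{x,x'\in Q}(f(v(x))-f(v(x')))^2+\sum_v\kappa_vf(v)^2,
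\]
where $f$ is taken to be 0 on heavy blocks. Then $f(v)^2\le M\cE_0(f)$.
[Sum the inequality $f(v)^2\le2(f(v)-f(v'))^2+2f(v')^2$, with $v'=v(x')$, over the at least $\gamma D^2/2$ pairs $x\in S_v$, $x'\in Q(x)$. Each $v'$ occurs at most $2D$ times, and $\kappa_{v'}\ge K/D$.]
By Lemma~\ref{Lthin}, the light blocks can be ordered so that
\begin{equation}\label{order0}
\runs(A)\le M\cE_0(A)\quad\text{for all }A.
\end{equation}
Let each block with $\kappa_v>\zeta$ be a \emph{group} by itself. Cut the sequence of remaining blocks into consecutive groups $\Gamma$ with $\zeta\le\kappa(\Gamma)\le2\zeta$, except that the last may have less slack. Put $c_\Gamma=\sum_{v\in\Gamma}c_v$.

\mn
\emph{Reserves.}
Call a block \emph{rich} if at least $r/2$ slots of its second batch hold sparse vertices. For $y$ in a rich block, let $\mu(y)$ be the proportion of the first $r/2$ such slots that hold $y$; elsewhere let $\mu=0$. We reveal only which blocks are rich, and $\mu$. Let $\theta=(\log K)^{-1/2}$. By the Chernoff bound, w.h.p.\ all heavy blocks are rich, all rich blocks have $j_v\ge\eps D$, and
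\[
\mu(y)\le\theta,\qquad\mu(N(y))\le M,\qquad\sum_z\mu(z)c_\Gamma(z)\le M\qquad\text{for all $y$ and $\Gamma$}.
\]
[For the last bound use \eqref{tame}, and that $q_z\ge1/(2D)$ for sparse $z$ in blocks with $j_v\ge\eps D$.]

Let $\mathcal B$ consist of the functions $c_\Gamma$ and, for rich $v$, the functions $y\mapsto\mu(N(y)\cap S_v)$. For $b\in\mathcal B$ and a block $v$, put $b[v]=\sum_{y\in S_v}\mu(y)b(y)$. Then
\begin{equation}\label{bv}
b[v]\le\theta,\qquad\sum_vb[v]\le M,\qquad\sum_{b\in\mathcal B}b[v]\le M .
\end{equation}

\mn
\emph{The set $I$.}
W.h.p.\ the slots supply $r/m$ independent samples of each variable of Section~\ref{Process}, with all vertices carried by the sampled values lying in slots. For the block variables, use the first batch for the draws. For the offers, use tests in the third batch, as follows. To sample the variable of $x$, first use at most $M$ tests of $x$ to \emph{open} it, with probability $M_1/D$ for a large enough $M_1=M_1(\eps)$. If it opens, go through the possible $x'$ in order, choosing each with the appropriate conditional probability, until one is chosen. These probabilities are at most $1/D'$, so one test of each $x'$ is enough. We expect at most $Mr/m$ openings in a cluster. So w.h.p.\ no vertex is tested more than $\eps\log n$ times, no block has $r/2$ successes, and Lemma~\ref{Ltest} applies.

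We apply Lemma~\ref{Llocal}(c), with $\beta=1/m$, to the following statistics:
\begin{itemize}
\item $\sigma_v$ and $\varphi_v$, for light $v$;
\item $\sum_{v\in\Gamma}F_v$ and $\sum_{v\in\Gamma}|F_v-\E F_v|$, for each group $\Gamma$, with $F_v=\sigma_v$ and with $F_v=c_v(I)$;
\item $\mu(\{y\in S_v:N(y)\cap I=\emptyset\})$, for rich $v$;
\item $\sum_{v\text{ heavy}}\chi_vb[v]$, for $b\in\mathcal B$.
\end{itemize}
The hypotheses follow from \eqref{tame}, \eqref{bv} and the bounds on $\mu$. Fix the resulting $I$.

Since $\pr(y\in I)\le10q_y$, \eqref{tame} gives $\E c_v(I)\le M\kappa_v$ and $\E|F_v-\E F_v|\le M\kappa_v$. A nonempty set $A$ of light blocks contains at most $\kappa(A)/\zeta+1$ groups and splits at most $2\runs(A)$. Hence, for both choices of $F_v$,
\begin{equation}\label{groupsum}
\Bigl|\sum_{v\in A}(F_v-\E F_v)\Bigr|\le\zeta\kappa(A)+M\zeta\runs(A).
\end{equation}

\mn
\emph{Leftover blocks.}
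For light $v$ let $P_v=\{x\in S_v:g(x)\psi_x\ge1/(10D)\}$. The bound on $\varphi_v$ gives $|P_v|\ge(1-\sqrt\eps)n_v\ge\rho_vD/2$. Call an uncovered light block \emph{unlucky} if fewer than $k$ slots of its second batch lie in $P_v$, and reveal which blocks are unlucky.

A block with $X\ge2k$ dense slots in this batch is unlucky with probability at most $(2\eps^{1/4})^X$. So w.h.p.\ all unlucky blocks are rich. A light block has $n_v/D'\ge\gamma/2$, so the binomial probabilities $\pr(X=i)$ at least double at each step up to $\gamma r/10$. Thus $\pr(X\le\gamma r/20\mid X\le r/2)\le2^{-\gamma r/20}$, and rich blocks are independently unlucky with probabilities at most $n^{-1/M}$. By \eqref{bv} and the Chernoff bound, w.h.p.\ $\sum_{v\text{ unlucky}}b[v]\le\sqrt\theta$ for all $b\in\mathcal B$.

Call the unlucky blocks and the uncovered heavy blocks \emph{leftover}. Since $\rho_v=o(1)$ for heavy $v$, we now have
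\begin{equation}\label{leftover}
\sum_{v\text{ leftover}}b[v]=o(1)\quad\text{for all }b\in\mathcal B .
\end{equation}
By \eqref{leftover}, Lemma~\ref{Lproc}(a) and Markov's inequality, each leftover block has a set $U_v$ with $\mu(U_v)\ge\gamma/2$ such that each vertex of $U_v$ has no neighbor in $I$, and has neighbors of total $\mu$-weight $o(1)$ in leftover blocks.

Select each $y\in U_v$ independently with probability $m_0\mu(y)/\mu(U_v)$, and let $I'$ be the set of selected vertices with no selected neighbor. This is a 1-local set. The statistics $|I'\cap U_v|/m_0$ have means $1-o(1)$, and the statistics $c_\Gamma(I')$ have means $o(1)$, by \eqref{leftover}. Apply Lemma~\ref{Llocal}(b) with $M$ for $C$ and $1/m_0$ for $\theta$. After discarding surplus vertices, we obtain an $I'$ with one vertex in each leftover block and
\begin{equation}\label{Iprime}
c_\Gamma(I')\le\zeta^2\quad\text{for all }\Gamma.
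\end{equation}

\mn
\emph{The weights.}
Let $I^*=I\cup I'$. Put $\omega(x)=w(x)\psi_x$ if the block of $x$ misses $I^*$ and $x$ has no neighbor in $I'$, and $\omega(x)=0$ otherwise. At most $Dc_v(I')$ dense vertices of $S_v$ have neighbors in $I'$. So (c) holds, and for uncovered $v$
\[
\sigma_v-Mc_v(I')\le\omega(S_v)\le\sigma_v .
\]
With Lemma~\ref{Lsupply} and the definitions, this gives (a).

For (b), write $\partial=\omega(\out W)+\omega(\inn W)$ and $t=\runs(A)$. If $x$ is not intact, then its block is heavy, or $I^*$ meets $T_x\cup S_{v(x)}$, or $Z_{Q(x)}>2$, or $w(N'(x))>\sqrt\eps/2$. The last two possibilities force $\kappa_{Q(x)}\ge1/M$ and $e_x\ge1/M$ respectively. [For the former use $\xi_x\le1+Mq_{v(x)}$.] Hence $\dam(v)\le M(\kappa_v+c_v(I^*))$ for uncovered $v$, and \eqref{groupsum} and \eqref{Iprime} give
\[
\dam(A)\le M(\kappa(A)+\zeta t).
\]
Consider the pairs $x,x'\in Q$ with $v(x)\in A$ and $v(x')\notin A$. One vertex of each such pair lies in $\out W\cup\inn W$, so the sum of $\omega(x)\omega(x')$ over all these pairs, in all clusters, is at most $\partial$. As intact vertices have weight at least $1/(10D)$, \eqref{order0} gives $t\le M(\partial+\kappa(A)+\dam(A))$. Since $M\zeta\ll1$, we conclude that both $t$ and $\dam(A)$ are at most $M(\partial+\kappa(A))\le M\cE(W)$.

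Lemma~\ref{Lsupply}, \eqref{groupsum} and \eqref{Iprime} now give
\[
\sum_{v\in A}\omega(S_v)\ge|A|+\kappa(A)/12-M\zeta(\partial+\kappa(A))\ge|A|+\kappa(A)/20-\partial/2 .
\]
Since $|A|>|Y|$,
\[
2\omega(\out W)=\partial+\sum_{v\in A}\omega(S_v)-\sum_{Q\in Y}\omega(Q)\ge\frac\partial2+\frac{\kappa(A)}{20}+\sum_{Q\in Y}(1-\omega(Q))\ge\frac{\cE(W)}{20}.
\]
This proves Proposition~\ref{Psparse}.\qed

\section{Matchings}\label{Match}

Fix the output of Proposition~\ref{Psparse}. From now on the nodes are the uncovered blocks and the clusters, and $W=A\cup Y$ is \emph{deficient} if it is as in part (b). Two edges $x,z$ \emph{conflict} if $z\in N'(x)$. It is enough to find a conflict-free set of edges, lying in the slots and in the support of $\omega$, that meets $\out W$ for every deficient $W$. By Hall's theorem such a set contains a matching of the uncovered blocks into the clusters, and this extends $I^*$ to an independent transversal.

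The next lemma, proved in Section~\ref{Conf}, disposes of the conflicts.

\begin{lemma}\label{Lconf}
Let $c>0$, and let $\eta_0$ be small enough in terms of $c$. Suppose we have a bipartite graph with ordered nodes, and a conflict graph on its edges, with neighborhoods $N'(x)$. Let $w\ge0$ be dyadic rational edge weights such that $w(N'(x))\le\eta_0$ whenever $w(x)>0$. Then some conflict-free subset of the support of $w$ meets $\out W$ for every nonempty $W$ with
\[
w(\out W)\ge c\Bigl(\runs(W)+\eta_0^{200}\sum_{x\text{ meets }W}w(x)w(N'(x))\Bigr).
\]
\end{lemma}

We first order the nodes. For a cluster $Q$, since $\omega(x)\le K/D\le\kappa_{v(x)}$,
\[
f(Q)^2\le(1-\omega(Q))f(Q)^2+2\sum_{x\in Q}\omega(x)\bigl[(f(Q)-f(v(x)))^2+f(v(x))^2\bigr]\le2\cE(f).
\]
Averaging in the same way over the edges at a block gives $f(v)^2\le8\cE(f)$. So Lemma~\ref{Lthin} gives an ordering with $\runs(W)=O(\cE(W))$, and $\cE(W)\ge1/8$ for $W\ne\emptyset$. In particular, there is an absolute constant $B$ such that
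\begin{equation}\label{union}
\sum_{W\neq\emptyset}n^{-B\cE(W)}\to0 .
\end{equation}
Note also that a deficient $W$ has
\begin{equation}\label{size}
|Y|<|A|\le\cE(W)D/K .
\end{equation}

\mn
\emph{Clean clusters.}
Let $Q'$ be the set of intact $x\in Q$ with $e_x\le\zeta$. If $|Q'|\ge(1-\delta)D$, we use the fifth batch to run up to $\log D+4r$ rounds, in each of which every vertex of $Q'$ is tested once. Each round with a success yields one of its successful vertices, chosen uniformly, and we stop when we have $k$ of these. In that case $Q$ is \emph{clean}. Given the set of clean clusters, the vertices so obtained are independent and uniform on their sets $Q'$.

The number of successes in a block is dominated by a binomial with mean $O(k)$, so w.h.p.\ it is always less than $r$, and Lemma~\ref{Ltest} applies. A cluster with $|Q'|\ge(1-\delta)D$ fails to be clean with probability at most
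\begin{equation}\label{coupon}
\binom{\log D+4r}{k}e^{-(1-2\delta)(\log D+4r-k)}\le D^{-1}n^{-\delta}.
\end{equation}
This is our only use of the term $\log D$. We deduce that w.h.p.
\begin{equation}\label{unclean}
\text{each deficient $W$ contains at most $C\cE(W)$ clusters that are not clean.}
\end{equation}
For clusters with $|Q'|\ge(1-\delta)D$, this follows from \eqref{coupon}, \eqref{size}, the Chernoff bound and \eqref{union}. Any other cluster has $\bar e\ge\delta\zeta/4$, or has at least $\delta D/3$ vertices that are not intact. So the edges from $A$ to such clusters have weight at most $C(\kappa(A)+\dam(A))\le C\cE(W)$, and the number of such clusters in $Y$ exceeds this weight by at most $\cE(W)$. We now condition on a set of clean clusters satisfying \eqref{unclean}.

\mn
\emph{The sample.}
We use three kinds of independent \emph{draws}:
\begin{itemize}
\item for each edge $x$, $k$ draws, each giving $x$ with probability $\omega(x)$ and nothing otherwise;
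\item for each uncovered block, the $k$ slots of Proposition~\ref{Psparse}(c), ignoring those whose vertices are not intact;
\item for each clean cluster, its $k$ vertices.
\end{itemize}
Those of the first kind take at most $3\eps^6\log n$ tests of each vertex, so w.h.p.\ they can be realized in the fourth batch.

Let $k\omega'(x)$ be the number of draws giving $x$. Then $\E\omega'(x)=O(\omega(x))$. Put $\eta_0=\eps^{1/4}$. Call an edge $x$ of the support of $\omega$ \emph{bad} if $\omega'(N'(x))>\eta_0$, and let $\omega''$ be $\omega'$ with the bad edges removed. For a set $F$ of edges let
\[
b(F)=\sum_{x\in F}\omega'(x)\min\{1,\omega'(N'(x))/\eta_0\}.
\]

\begin{claim}\label{Cmgf}
Given the outcomes of any $i$ of the draws,
\begin{align}
\E e^{kb(F)/4}&\le\exp\Bigl[i+O(k/\eta_0)\sum_{x\in F}\omega(x)\omega(N'(x))\Bigr],\label{mgf}\\
\pr(\omega''(F)<\omega(F)/4)&\le2\exp[i-k\omega(F)/20].\label{lower}
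\end{align}
\end{claim}

\begin{proof}
Color the draws red and blue at random. Define $b'$ like $b(F)$, but using only red draws for $\omega'(x)$ and only blue draws for $\omega'(N'(x))$. By subadditivity of $\min\{1,\cdot\}$, the average of $b'$ over colorings is at least $b(F)/4$. So by Jensen's inequality it is enough to bound $\E e^{kb'}$ for a fixed coloring.

Averaging over the red draws, and using $e^t\le1+2t$ on $[0,1]$, gives at most
\[
\exp\Bigl[O(k/\eta_0)\sum_z\omega'_{\rm blue}(z)\,\omega(N'(z)\cap F)\Bigr].
\]
Each blue draw contributes $O(\sqrt\eps/\eta_0)\le1$ to this exponent, so we can average over the blue draws in the same way. Each fixed draw costs a factor of at most $e$. This proves \eqref{mgf}.

For \eqref{lower}, note that $\omega''(F)\ge\omega'(F)-b(F)$. The draws of the first kind give $\pr(\omega'(F)<\omega(F)/2)\le\exp[i-k\omega(F)/8]$, and \eqref{mgf} bounds the probability that $b(F)>\omega(F)/4$.
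\end{proof}

By Proposition~\ref{Psparse}(a), $\sum_{x\text{ meets }W}\omega(x)\omega(N'(x))\le\eps^{-48}\cE(W)$. So \eqref{mgf} and \eqref{union} show that w.h.p.
\[
\sum_{x\text{ meets }W}\omega''(x)\omega''(N'(x))\le\eta_0^{-200}\cE(W)\quad\text{for all }W.
\]
Theorem~\ref{TIT} therefore follows from Lemma~\ref{Lconf}, applied to $\omega''$, and the next claim.

\begin{claim}
W.h.p.\ $\omega''(\out W)=\Omega(\cE(W))$ for every deficient $W$.
\end{claim}

\begin{proof}
The bound \eqref{lower} is much too weak for \eqref{union}, and we need to treat separately the nodes most of whose edges leave $W$. First, two facts hold w.h.p.

(i) No edge with $e_x\le\zeta$ is bad. [Here $\E\omega'(N'(x))\le M\zeta$, so the probability is at most $(M\zeta)^{\eta_0k}\le n^{-3}$.]

(ii) At most $k/4$ of the draws of any one block are bad. [The neighborhoods of its vertices are disjoint. So some $\zeta D$ of them are bad with probability at most $2^{D'}e^{-k\eta_0\zeta D}\le n^{-2}$. Which of them are bad is independent of the block's own draws, and otherwise each of these is bad with probability at most $M\zeta$.]

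Fix a deficient $W=A\cup Y$ and write $\cE=\cE(W)$. Let $W_1$ consist of the blocks of $A$ with at most $\zeta D$ intact edges to $Y$, and the clean clusters outside $Y$ with at most $\zeta D$ intact edges to blocks outside $A$. Let $c$ be a small absolute constant.

Suppose $|W_1|\ge c\,\cE$. Each draw of a node of $W_1$ fails to give an edge of $\out W$ with probability at most $M\zeta$. So a quarter of these draws fail with probability at most $(M\zeta)^{k|W_1|/4}\le n^{-B\cE}$. By \eqref{union}, (i) and (ii), w.h.p.\ every such $W$ has $\omega''(\out W)\ge c\,\cE/2$.

Now suppose $|W_1|<c\,\cE$. The edges of $\out W$ that avoid $W_1$ then have $\omega$-weight at least $\cE/50$. We capture most of them in a set with a short description, in the manner of Sapozhenko \cite{Sap}. Let $U$ contain each node independently with probability $10/(\zeta D)$. Let $A'$ be the set of blocks with an intact edge to $Y\cap U$. Let $Y'$ be the set of clusters that are not clean, or that have an intact edge to a block of $U\sm A$. Let $F$ be the set of edges between $A'$ and $Y'$, and let
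\[
T=(A'\sm A)\cup(Y'\cap Y).
\]
Then $F$ is determined by $U$ and $W\cap U$, and $F\cap\out W$ is the set of edges of $F$ that avoid $T$.

An edge of $\out W$ that avoids $W_1$ lies in $F$ with probability at least $1-2e^{-10}$. There are at most $10D\cE$ intact edges in $\inn W$, so \eqref{unclean} gives $\E|T|\le C\cE$. Using \eqref{size} and Markov's inequality, we find that with probability at least $1/2$
\begin{equation}\label{container}
\omega(F\cap\out W)\ge\cE/100,\qquad|T|\le C\cE,\qquad|W\cap U|\le C\cE/K .
\end{equation}
These imply $\omega(F)\le C\cE$ and, since $W\cap U\ne\emptyset$, also $\cE\ge K/C$. By averaging over $U$, it is enough to show, uniformly for fixed $U$, that w.h.p.\ every $W$ satisfying \eqref{container} has $\omega''(\out W)\ge\cE/400$.

Suppose $W$ does not. For each node of $T$ that meets a drawn edge of $F$, mark one such draw and the relevant end. Let $F'$ be $F$ without the edges at the marked nodes. Then $F'\supseteq F\cap\out W$, and every drawn edge of $F'$ lies in $\out W$. So $\omega(F')\ge\cE/100$ and $\omega''(F')<\omega(F')/4$.

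Fix $j=\lceil\cE\rceil$. There are at most $n^{Cj/K}$ choices for $F$. The expected number of ways to mark at most $Cj$ draws with outcomes in $F$, together with ends, is at most
\[
\sum_{i\le Cj}(Ckj)^i/i!\le e^{Cj\log k}.
\]
The marking determines $F'$, and \eqref{lower} applies given the marked outcomes. So the probability of failure is at most
\[
\sum_{j\ge K/C}2\exp\bigl[Cj(\log n)/K+Cj\log k-kj/4000\bigr],
\]
which tends to 0 because $K$ is large.
\end{proof}

\section{Concentration}\label{Conc}

Here we prove Lemma~\ref{Llocal}, writing $C'$ for constants that depend only on $C$. For (b) we use repeated halving with the Local Lemma, as in \cite{Alon,LS}. A single halving step is covered by the following lemma. The device of splitting coefficients by size is taken from Harvey \cite{Harvey}.

\begin{lemma}\label{Lsigns}
Let $F_i$ be functions of independent uniform signs, and suppose that flipping sign $y$ changes $F_i$ by at most $c_i(y)\le\theta$. If all the sums $\sum_yc_i(y)$ and $\sum_ic_i(y)$ are at most $C$, and $\theta$ is small in terms of $C$, then some outcome has $|F_i-\E F_i|\le\theta^{1/3}$ for all $i$.
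\end{lemma}

\begin{proof}
For $b=\theta,\theta/2,\ldots$ let $V_{i,b}=\{y:c_i(y)>b/2\}$. Let $G_{i,b}$ be the conditional mean of $F_i$ given the signs in $V_{i,b}$, minus that given the signs in $V_{i,2b}$. Then $F_i-\E F_i=\sum_bG_{i,b}$, and the Azuma--Hoeffding inequality gives the tail bound of Lemma~\ref{LLL}. For each $b$, a sign lies in at most $2C/b$ of the sets $V_{i,b}$, so we may take $x_{i,b}=b^2$ and $q=4C\theta$. Since $\sum_bb|V_{i,b}|\le4C$, Lemma~\ref{LLL} gives $\sum_b|G_{i,b}|\le C'\sqrt{\theta\log(1/\theta)}$.
\end{proof}

\mn
\emph{Proof of Lemma~\ref{Llocal}(a).}
Changing a variable from null to $\alpha$ changes $F$ by at most $\sum_{\alpha'\in B(\alpha)}c(\alpha')$, where $B(\alpha)$ is the ball of radius $C$ about $\alpha$ among the values that occur. A given path of $J$ occurs with probability at most the product of the probabilities of its values. Summing over paths shows that $\E|B(\alpha)|\le C'$, even if a bounded number of other values are forced to occur. Summing over paths from $\alpha'$ to $\alpha$, the Efron--Stein inequality now gives
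\[
\operatorname{Var}F\le\sum_\alpha p(\alpha)\,\E\Bigl[C\theta|B(\alpha)|\sum_{\alpha'\in B(\alpha)}c(\alpha')\Bigm|\alpha\Bigr]\le C'\theta\sum_{\alpha'}p(\alpha')c(\alpha')\le C'\theta .
\]
Resetting at most $C$ variables changes $F$ by at most $C\theta$ times the total size of the balls about their old and new values. By the same path count, this size has second moment at most $C'$.\qed

\mn
\emph{Proof of Lemma~\ref{Llocal}(b).}
By continuity we may take the probabilities to be dyadic rationals. Suppose they are all multiples of $\tau\le1/2$. For each variable, pair up the outcomes (including null) whose probabilities are odd multiples of $\tau$. In each pair, move mass $\tau$ from one outcome to the other according to a random sign. The new probabilities are multiples of $2\tau$, and at most twice the old ones. We repeat this until the outcome is determined.

We keep track of three families of functions of $p$: the means $\E_pF_i$, the sums $\sum_\alpha p(\alpha)c_i(\alpha)$, and the degrees $p(N_J(\alpha))$ for $p(\alpha)>0$. Each is unchanged on average by a step. Suppose the last two families are bounded by $2C$. Flipping the sign of the pair $\{\alpha,\alpha'\}$ changes the new mean of $F_i$ by at most $2\tau(d_i(\alpha)+d_i(\alpha'))$. Here $d_i(\text{null})=0$ and
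\[
d_i(\alpha)=\sum c_i(\alpha_j)\prod_{l=1}^j2p(\alpha_l),
\]
the sum being over paths $\alpha=\alpha_0,\ldots,\alpha_j$ of $J$ with $j\le C$. The degree bound gives $d_i(\alpha)\le C'\theta$ and $\sum_id_i(\alpha)\le C'$. Reversing the paths gives $\sum_\alpha p(\alpha)d_i(\alpha)\le C'$. A paired value has $p(\alpha)\ge\tau$, and has at most $2C/\tau$ neighbors of positive probability. So Lemma~\ref{Lsigns} applies to all three families together, with $C'\tau$ in place of $\theta$.

Choose $\tau_0$ small in terms of $C$ and $\beta$, and use these signs while $\tau\le\tau_0$. The total change in each function is $O((C'\tau_0)^{1/3})\le\min\{C,\beta/2\}$, so the bound $2C$ persists. During the remaining $O(\log(1/\tau_0))$ steps, the last two families stay below $2C/\tau_0$. In these steps we apply Lemma~\ref{Lsigns} to the means alone. Their coefficients are at most $\theta$ times a constant depending on $C$ and $\tau_0$, so for small $\theta$ the further change is at most $\beta/2$.\qed

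\mn
\emph{Proof of Lemma~\ref{Llocal}(c).}
Let $\hat p$ be the product of the empirical distributions of the variables. By the Chernoff bound, w.h.p.\ $\hat p(N_J(\alpha))\le C'$ for all sampled $\alpha$, and $\sum_\alpha\hat p(\alpha)c_i(\alpha)\le C'$ for all $i$.

Let $G_i=\min\{1,|F_i-\E F_i|\}$, and let $\hat G_i$ be its mean under $\hat p$. We use Hoeffding's averaging argument \cite{Hoeffding}. Randomly permuting the samples of each variable produces $N$ independent outcomes of the original experiment, and $N\hat G_i$ is the conditional mean, given the samples, of the sum of $G_i$ over these outcomes. So by Jensen's inequality and (a),
\[
\E e^{\lambda N\hat G_i}\le(\E e^{\lambda G_i})^N\le(1+C'e^\lambda\sqrt\theta)^N\le2^N,
\]
for any fixed $\lambda$ and small enough $\theta$. Taking $\lambda$ large in terms of $C$ and $\beta$, we find that w.h.p.\ $\hat G_i\le\beta/2$ for all $i$. Now apply (b) to $\hat p$ and the $G_i$'s, with $\beta/2$ for $\beta$.\qed

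\section{Proof of Lemma~\ref{Lconf}}\label{Conf}

We again round by halving, but must now preserve a quantity for every set $W$. As in \cite{BL,BST}, we apply the Local Lemma only to connected sets. Lemma~\ref{Lsparsify} supplies the graphs of bounded degree in which connectivity is measured.

\begin{lemma}\label{Luniform}
Let $C\geq 1$ be fixed and $\theta$ small. Let $\cF$ be a family of subsets of a finite set of \emph{atoms}, closed under taking subsets. For $y$ in a finite index set, let $\phi_y:\cF\to[0,\theta]$ satisfy $\phi_y(\emptyset)=0$ and
\[
|\phi_y(U)-\phi_y(U')|\le\sum_{a\in U\sm U'}h(y,a)\qquad(U'\subseteq U\in\cF),
\]
where $h\ge0$ has row and column sums at most $\Delta=\theta^{-C}$. Then there are signs $s_y$ such that
\[
\Bigl|\sum_ys_y\phi_y(U)\Bigr|\le\theta^{1/3}\Bigl(|U|+\sum_y\phi_y(U)\Bigr)\quad\text{for all }U\in\cF .
\]
\end{lemma}

\begin{proof}
For $b=\theta,\theta/2,\ldots$ let $\phi^b_y=\min\{\phi_y,b\}-\min\{\phi_y,b/2\}$, so that $\phi_y=\sum_b\phi_y^b$. For each $b$, take $h'$ from Lemma~\ref{Lsparsify} with $\beta=b^2/(6\Delta)$. Say that $y$ \emph{sees} $a$ if $h'(y,a)>0$, and join two atoms if some $y$ sees both. All degrees are at most $b^{-O(C)}$, so each $y$ sees at most $b^{-O(Ci)}$ connected sets of size $i$. For connected $U\in\cF$, let $V_b(U)$ be the set of those $y$ that see $U$ and have $\phi_y(U)>b/2$.

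Apply Lemma~\ref{LLL} with $x_{b,U}=b^{C'|U|}$, for a large $C'=C'(C)$, and with $q=\theta$. (There are only finitely many choices of signs, so it does not matter that there are infinitely many $b$'s.) We get signs such that, for all $b$ and all connected $U\in\cF$,
\begin{equation}\label{conn}
\Bigl|\sum_{y\in V_b(U)}s_y\phi_y^b(U)\Bigr|\le C''\Bigl(\sqrt{b\log(1/b)}\,|U|+\sqrt{\theta\log(1/\theta)}\,b|V_b(U)|\Bigr),
\end{equation}
where $C''$ depends only on $C$.

Now fix $b$ and any $U\in\cF$, with components $U_i$. Each $y$ sees at most one component. Call this component $U_y$, with $U_y=\emptyset$ if there is none. Let $T$ be the set of $y$ with $\sum_{a\in U}h(y,a)>b/2$, so that $|T|\le2\Delta|U|/b$. For $y\notin T$ we have $\phi_y\le b/2$ on all subsets of $U$. Let $T_i=\{y\in T:U_y=U_i\}$. Since $h'(T\times U)=\sum_ih'(T_i\times U_i)$,
\[
\sum_{y\in T}|\phi_y(U)-\phi_y(U_y)|\le h(T\times U)-\sum_ih(T_i\times U_i)\le2\beta(|T|+|U|)\le b|U| .
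\]
So $\sum_ys_y\phi_y^b(U)$ is within $b|U|$ of the total, over the components, of the sums in \eqref{conn}. Also
\[
\sum_i|V_b(U_i)|\le|\{y:\phi_y(U)>b/4\}|+4|U| .
\]
Summing over $b$ gives the lemma, since $\sum_bb\,|\{y:\phi_y(U)>b/4\}|\le8\sum_y\phi_y(U)$.
\end{proof}

We turn to the setting of Lemma~\ref{Lconf}. Denote the original weights by $w_0$, and put
\[
T(W)=w_0(\out W)+\runs(W)+\eta_0^{200}\sum_{x\text{ meets }W}w_0(x)w_0(N'(x)).
\]
For $\eta=\eta_0,\eta_0/2,\ldots$, let \emph{class $\eta$} be the set of edges of the support with $\eta/2<w_0(N'(x))\le\eta$. Edges of the support that belong to no class have no conflicts within the support.

We process the classes in this order, never enlarging the support. Processing a class changes its weights and deletes some edges of later classes, and leaves the surviving edges of the class with no conflicts in the support. We will show that it decreases each $w(\out W)$ by $O(\eta^{1/300})T(W)$. The total decrease is then $O(\eta_0^{1/300})T(W)$. For the sets in the lemma this is less than $w_0(\out W)$, so the final support is as required.

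\mn
\emph{One step.}
Let $Z$ be a subset of class $\eta$ on which the current weights $w$ are multiples of $\tau$. A \emph{step} changes each odd multiple by $\pm\tau$. Suppose that each $y\in Z$ has a measure $\nu_y$ on the edges, of total mass at most 1, and let $\nu=\sum_{y\in Z}w(y)\nu_y$. We track the quantities
\begin{equation}\label{track}
\nu(\out W)\qquad\text{and}\qquad\nu[W]:=\sum_x\nu(x)\,|\{\text{ends of $x$ in }W\}| .
\end{equation}

\begin{claim}\label{Cstep}
Suppose we have two such families of measures, each with $\nu[W]\le\eta^{-202}T(W)$ for all $W$. Let $\tau\le\theta\le\eta^{1/100}$ and $\tau\ge\theta^{101}$. Then some step changes each quantity $X$ in \eqref{track} by $O(\theta^{1/3})(T(W)+X)$.

If also $\tau\le\theta\eta$, and $w(N'(x)\cap Z)\le2\eta$ for all $x\in Z$ of positive weight, then the step may be required to change each of these degrees by $O(\theta^{1/3}\eta)$.
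\end{claim}

\begin{proof}
For each family, split the edges into parallel copies of $\nu$-mass at most $\tau$. List the ends of the edges in the order of their nodes. Cut this list into consecutive \emph{cells} of mass between $\tau$ and $2\tau$ (the last may be smaller). An atom is a run of at most $N=\eta^{-202}/\tau$ consecutive cells. For any $W$, the set of ends at $W$ agrees with a union of $O(T(W))$ atoms, apart from ends of mass at most $4\tau\runs(W)$. That mass at most doubles in the step.

The quantities in \eqref{track} make sense for any set of ends, and so for any set $U$ of atoms. For each $y$ whose weight is an odd multiple of $\tau$, take
\[
\phi_y(U)=\tau\nu_y(\out U)\quad\text{or}\quad\phi_y(U)=\tau\nu_y[U]/2,\qquad h(y,a)=\tau\nu_y[a].
\]
The row and column sums of $h$ are at most $2\tau N^2=\theta^{-O(1)}$. Use a separate copy of the atoms for each family and each of the two quantities, and let $\cF$ consist of the subsets of the separate copies.

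For the degrees, add an atom for each $x$, put its singleton in $\cF$, and let $\phi_y(\{x\})=h(y,x)=(\tau/\eta)\one[y\in N'(x)]$. This adds at most 2 to any row or column sum. Now apply Lemma~\ref{Luniform}.
\end{proof}

\mn
\emph{First stage.}
Let $Z$ be what remains of class $\eta$. As the first family take the unit masses at the edges $y$, so that $\nu=w|_Z$. As the second, take $\nu_y$ to be $w/\eta$ restricted to the edges of $N'(y)$ in later classes. All these edges still have weights at most $w_0$. So initially both families satisfy
\begin{equation}\label{start}
\nu(\out W)=O(T(W)),\qquad\nu[W]=O(\eta^{-201}T(W)).
\end{equation}
Perform steps with $\theta=\tau/\eta$, doubling $\tau$ each time, for as long as $\tau\le\eta^{1.01}$. The errors in Claim~\ref{Cstep} form a geometric series. So \eqref{start} persists, degrees within $Z$ stay below $2\eta$, and $w(\out W)$ changes by $O(\eta^{1/300})T(W)$.

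Call the resulting weights $w_1$. Each surviving edge of $Z$ has weight at least $\eta^{1.01}$, and so conflicts with at most $2\eta^{-0.01}$ others. We can therefore partition the survivors into $O(\eta^{-0.01})$ conflict-free sets.

\mn
\emph{Second stage.}
Take these sets in turn, and let $Z$ be what remains of the current one. Use the unit masses and the measures $\nu_y=w_1|_{N'(y)}/(3\eta)$. In both cases $\nu$ is at most the sum of the two measures $\nu$ at the end of the first stage, so \eqref{start} holds. Perform steps with $\theta=\tau$ for as long as $\tau\le\eta^{1/2}$. This preserves \eqref{start} and changes $w(\out W)$ by $O(\eta^{1/6})T(W)$.

Then delete every edge that conflicts with a survivor in $Z$. Each survivor has weight at least $\eta^{1/2}$. So, with $\nu$ referring to the second family, the weight deleted from $\out W$ is at most
\[
\sum_{y\in Z:\,w(y)>0}3\eta\,\nu_y(\out W)\le3\eta^{1/2}\nu(\out W)=O(\eta^{1/2})T(W).
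\]
Over all the sets, the second stage costs $O(\eta^{1/6-1/100})T(W)$, and it leaves the survivors of class $\eta$ without conflicts. This proves Lemma~\ref{Lconf}, and with it Theorem~\ref{TIT}.\qed

\end{document}
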